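\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,enumerate}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\XX}{\mathcal X}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\sd}{\operatorname{sd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Subgroups of groups with finite classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group with a recursive $n$-dimensional classifying space embeds, as a malnormal subgroup, into a group with a finite $n$-dimensional classifying space. It follows that a finitely generated group embeds into the fundamental group of a closed aspherical manifold if and only if it is recursively presented and has finite cohomological dimension. If that dimension is $n\ge 2$, the group embeds into a group with a finite classifying space of dimension $n+1$, and for every $n$ this bound is sharp. Every countable group of cohomological dimension $n$ embeds into a group of type FP of the same dimension.
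\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Our aim is the embedding theorem below; Theorem \ref{th:main} is a more precise form of it. A simplicial complex is called \emph{recursive} if its vertices are natural numbers and its set of simplices is recursively enumerable. A group $H$ is of \emph{type F} if it has a finite $K(H,1)$.

\begin{theorem}\label{A}
Let $n\ge2$. A group $G$ that has a recursive $K(G,1)$ of dimension at most $n$ embeds into a group $H$ that has a finite $K(H,1)$ of dimension at most $n$. The image of $G$ is malnormal in $H$ and has the congruence extension property.
\end{theorem}

The last property means that every normal subgroup of $G$ is the intersection of $G$ with a normal subgroup of $H$. For groups given by finitely generated recursive aspherical presentations, so for $n=2$, the first assertion is the theorem of Sapir \cite{Sap}.

At the price of one dimension, no assumption on the computability of a $K(G,1)$ is needed. Write $\cd$ and $\hd$ for the cohomological and the homological dimension over $\Z$, and recall that $\hd\le\cd$.

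\begin{theorem}\label{B}
Let $n\ge 2$.
\begin{enumerate}
\item Every recursively presented group $G$ with $\hd G\le n$ embeds into a group $H$ with a finite $K(H,1)$ of dimension at most $n+1$.
\item There is a finitely generated recursively presented group $G$ with an $n$-dimensional $K(G,1)$ which embeds into no group $H$ of type F with $\cd H\le n$. If $n\ge3$, there is a finitely presented such $G$.
\end{enumerate}
\end{theorem}

By the reflection group trick of Davis \cite[Chapter 11]{Dav}, every group of type F is a retract of the fundamental group of a closed aspherical manifold. Conversely, such a fundamental group is finitely presented and has finite cohomological dimension. So Theorem \ref{B}(1) determines all finitely generated subgroups of these groups.

\begin{theorem}\label{C}
The following are equivalent for a finitely generated group $G$.
\begin{enumerate}
\item $G$ is recursively presented and $\cd G<\infty$.
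\item $G$ embeds into a group of type F.
\item $G$ embeds into the fundamental group of a closed aspherical manifold.
\end{enumerate}
\end{theorem}

There is also a homological version for groups that need not be recursively presented. In it no dimension is lost.

\begin{theorem}\label{D}
Let $n\ge2$. Every countable group $G$ with $\cd G\le n$ embeds into a group $H$ that acts freely and cocompactly on an acyclic complex of dimension at most $n$. In particular, $H$ is of type FP and $\cd H\le n$.
\end{theorem}

Higman \cite{Hig} proved that recursively presented groups embed into finitely presented groups, and Leary \cite{Le2} that countable groups embed into groups of type $\mathrm{FP}_2$. Fournier-Facio and Zaremsky \cite{FZ} showed that the rope trick, on which both proofs rest, does not yield groups of type $\mathrm{FP}_3$ outside degenerate cases. Recently Bartholdi and Mikhailov \cite{BM} embedded all recursively presented groups into a group of type $\mathrm F_n$, and every countable group into a group of type $\mathrm{FP}_n$. The case of $\mathrm F_\infty$ is the subject of \cite{OAI}, and $\mathrm{FP}_\infty$ is treated in the appendix of \cite{BM}. The $\mathrm F_n$ and $\mathrm F_\infty$ overgroups in these papers contain every finitely presented group, so they have torsion and infinite cohomological dimension. Theorem \ref{C} cannot be proved by means of a universal group, even for groups of a fixed dimension $n\ge3$ (Proposition \ref{p:univ}). Sapir's theorem is the only earlier general embedding theorem into groups of type F known to us. A malnormal Higman embedding with the congruence extension property was first obtained by Wagner \cite{Wag}. His theorem also controls distortion and the word problem, which we do not consider.

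The difficulty in Theorem \ref{A} is that the usual ways of absorbing infinitely many cells create infinitely many new cells of higher dimension. In dimension 2, Sapir avoids this with $S$-machines and a subgroup having the congruence extension property. We use a homotopical form of that property, which we call \emph{fillability}, and argue in three steps.

First, every infinite cyclic cover of a finite $n$-complex has a fillable map to a finite $n$-complex (Lemma \ref{l:per}). This is modelled on the groups of Bestvina and Brady \cite{BB}; for a trivial cover it is essentially a construction of Leary \cite{Le1}. Second, we iterate the first step and obtain the same conclusion for infinitely many copies of any complex that is periodic in several directions, up to tests of whether a coordinate is zero (Proposition \ref{p:counter}). The coordinates are encoded by prime powers, as in the work of Minsky \cite{Min} and Conway \cite{Con}. Third, we place a given $n$-complex inside a fixed periodic one and replace all simplices by acyclic blocks, in the manner of Kan and Thurston \cite{KT}. Coning off the blocks restores the simplices, as in Quillen's plus construction, and counter machines decide which blocks are coned off. The embedding theorems of Higman and Sapir are not used.

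The following questions are left open by Theorem \ref{B}(2) and Proposition \ref{p:univ}.

\begin{prob}
Does every finitely presented group with a (possibly non-recursive) aspherical presentation embed into a group with a finite aspherical presentation?
\end{prob}

\begin{prob}
Does some group of type F contain all groups with finite aspherical presentations?
\end{prob}

\section{Preliminaries}

\subsection{Asphericity and gluing}

A \emph{complex} is a CW complex, possibly empty or disconnected. Maps used for gluing are taken to be cellular, and a \emph{free action} is one that permutes the cells freely. Coverings need not be connected or surjective. A complex is \emph{aspherical} if all its components are. A map is \emph{$\pi_1$-injective} if it is so on every component. We put $\N=\{0,1,2,\dots\}$.

For maps $Y\leftarrow X\to K$, we denote the double mapping cylinder by $Y\cup_XK$. If one of the maps is the inclusion of a subcomplex, we use instead the ordinary pushout, which is homotopy equivalent to it. The first lemma is Whitehead's theorem on graphs of aspherical spaces (see \cite[Section 1.B]{Hat}).

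\begin{lemma}\label{l:wh}
If $X,Y,K$ are aspherical and the maps $X\to Y$, $X\to K$ are $\pi_1$-injective, then $Y\cup_XK$ is aspherical and the maps from $Y$ and $K$ to it are $\pi_1$-injective.
\end{lemma}

The next lemma is also standard. One adds one simplex at a time, uses the gluing theorem for homotopy equivalences or the Mayer--Vietoris sequence, and passes to the limit.

\begin{lemma}\label{l:carrier}
Let $M$ be a simplicial complex. Let a complex $Y$ be the union of subcomplexes $Y(\sigma)$, indexed by the closed simplices of $M$, with $Y(\sigma)\cap Y(\tau)=Y(\sigma\cap\tau)$ and $Y(\emptyset)=\emptyset$. Then there is a map $f\colon Y\to M$ with $f(Y(\sigma))\subset\sigma$ for all $\sigma$. If all $Y(\sigma)$ are contractible, $f$ is a homotopy equivalence. If all $Y(\sigma)$ are acyclic, the pull-back of $f$ to every covering of $M$ induces an isomorphism in integral homology.
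\end{lemma}

Call a complex \emph{$k$-finite} if it is homotopy equivalent to a finite complex of dimension at most $k$. The latter can be chosen simplicial \cite[Theorem 2C.5]{Hat}. Only the empty complex is $(-1)$-finite.

\begin{lemma}\label{l:fin}
(a) If $Y,K$ are $k$-finite and $X$ is $(k-1)$-finite, then $Y\cup_XK$ is $k$-finite.

(b) If $\Z$ acts freely on a $(k-1)$-finite complex $V$, then $V/\Z$ is $k$-finite.
\end{lemma}

\begin{proof}
The quotient $V/\Z$ is homotopy equivalent to $(V\times\R)/\Z$, the mapping torus of the generator. The homotopy types of double mapping cylinders and mapping tori do not change when the spaces are replaced by finite models and the maps by the corresponding cellular maps.
\end{proof}

\subsection{Fillable maps}

\begin{df}
A map $X\to Y$ is \emph{fillable} if the following holds for every covering $Y'\to Y$, with pull-back $X'\to X$, and every map from $X'$ to an aspherical complex $K$: the \emph{filling} $Y'\cup_{X'}K$ is aspherical, and the map from $K$ to it is $\pi_1$-injective.
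\end{df}

The complexes $X$ and $Y$ need not be aspherical, and the map $X'\to K$ need not be $\pi_1$-injective. For classifying spaces the definition is related to the Cohen--Lyndon property \cite{CL}, required here for all normal subgroups at once.

\begin{lemma}\label{l:fill}
\begin{enumerate}[(a)]
\item Homotopy equivalences are fillable, and so are compositions of fillable maps.
\item If $X\to Y$ is fillable and $X\to X_1$ is any map, then $X_1\to Y\cup_XX_1$ is fillable.
\item A countable disjoint union of fillable maps is fillable.
\item If $A$ is aspherical, then $X\to X\sqcup A$ is fillable.
\end{enumerate}
\end{lemma}

\begin{proof}
A filling of a homotopy equivalence is equivalent to $K$. For maps $X\to Y\to W$ we have $W'\cup_{X'}K\simeq W'\cup_{Y'}(Y'\cup_{X'}K)$. This gives (a). A covering of $Y\cup_XX_1$ has the form $Y'\cup_{X'}X_1'$, and its filling by $K$ is equivalent to $Y'\cup_{X'}K$. This gives (b). For (c), attach the summands to $K$ one at a time and take the union. In (d), a filling is equivalent to $K\sqcup A'$.
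\end{proof}

\begin{lemma}\label{l:mal}
Let $X\to Y$ be fillable and let $X$ be aspherical. Then $Y$ is aspherical and the map is $\pi_1$-injective. If $X,Y$ are connected, then $G=\pi_1X$ is malnormal in $H=\pi_1Y$ and has the congruence extension property.
\end{lemma}

\begin{proof}
For the first claim take $Y'=Y$ and $K=X$. If $N$ is normal in $G$, the filling by $K(G/N,1)$ shows that $G/N$ embeds into the quotient of $H$ by the normal closure of $N$.

Let $h\in H\setminus G$ and $g\in G\cap hGh^{-1}$. Let $Y'$ be the covering with group $\langle g\rangle$. The double cosets $\langle g\rangle G$ and $\langle g\rangle hG$ give distinct components $X_1,X_h$ of $X'$, and the fundamental group of each maps isomorphically onto $\pi_1Y'$. Let $K$ be $X'$ with $X_h$ collapsed to a point. Then $\pi_1Y'$ dies in the filling, while $\pi_1X_1$ embeds. So $g=1$.
\end{proof}

\section{Two auxiliary complexes}

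\subsection{Thickenings}

Both complexes of this section are built simplex by simplex in the following way.

\begin{df}
Let $X$ be a finite simplicial complex. Let $Y(\emptyset)$ be empty or a point outside $X$. Go through the closed simplices $\sigma$ of $X$, taking each one after its faces. If all simplices of a subcomplex $M$ have been treated, write $Y(M)=Y(\emptyset)\cup\bigcup_{\tau\subset M}Y(\tau)$. Put
$$Y^\circ(\sigma)=Y(\partial\sigma)\cup_{\partial\sigma}\sigma,$$
and add new cells to $Y^\circ(\sigma)$ to obtain a finite complex $Y(\sigma)$. We call $Y=Y(X)$ a \emph{thickening} of $X$ if every $Y(\sigma)$ is aspherical and every inclusion $Y^\circ(\sigma)\subset Y(\sigma)$ is $\pi_1$-injective.
\end{df}

The assignment $M\mapsto Y(M)$ preserves unions and intersections, and $Y(M)\cap X=M$.

\begin{lemma}\label{l:thick}
Let $Y$ be a thickening of $X$. Let $Y'\to Y$ be a covering, denote preimages in $Y'$ by primes, and let $X'\to K$ be a map to an aspherical complex. Then for all subcomplexes $N\subset M\subset X$, the complex $E(M)=Y(M)'\cup_{M'}K$ is aspherical and $E(N)\to E(M)$ is $\pi_1$-injective. In particular, the inclusion $X\subset Y$ is fillable.
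\end{lemma}

\begin{proof}
We use induction on the number of simplices of $X$, for all coverings and all $K$ at once. If $X$ is empty, then $E(X)$ is the disjoint union of $K$ and a discrete set. In general we may assume that $M=X\ne N$. Choose a maximal simplex $\sigma$ of $X$ not contained in $N$, and let $X_0$ be $X$ without the interior of $\sigma$. Then
\begin{equation}\label{e:glue}
E(X)=Y(\sigma)'\cup_{Y^\circ(\sigma)'}E(X_0).
\end{equation}

The complex $\sigma'$ is a disjoint union of simplices. By the inductive hypothesis for $\partial\sigma$, with $\sigma'$ in the role of $K$, the complex $Y^\circ(\sigma)'$ is aspherical. Moreover
$$E(\partial\sigma)=Y^\circ(\sigma)'\cup_{\sigma'}K,$$
so $Y^\circ(\sigma)'\to E(\partial\sigma)$ is $\pi_1$-injective by Lemma \ref{l:wh}. By the inductive hypothesis for $X_0$, the complex $E(X_0)$ is aspherical and the maps from $E(\partial\sigma)$ and $E(N)$ to it are $\pi_1$-injective. Hence Lemma \ref{l:wh} applies to \eqref{e:glue} and gives both assertions. For fillability take $N=\emptyset$.
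\end{proof}

\subsection{Periodic complexes}

\begin{lemma}\label{l:per}
Let $\Z$ act freely on a complex $A$, with $k$-finite quotient. Then $A$ is an invariant subcomplex of a $k$-finite complex $V$ with a free $\Z$-action, and the inclusion $A\subset V$ is fillable.
\end{lemma}

\begin{proof}
Choose a homotopy equivalence $W\to A/\Z$, where $W$ is a finite simplicial complex of dimension at most $k$. The induced $\Z$-covering $\widehat W\to W$ is the pull-back of $\R\to S^1$ under some map $\xi\colon W\to S^1\subset\mathbb C$.

We define a thickening $Y$ of $W$, and extend $\xi$ to it, by $Y(\emptyset)=\emptyset$ and
$$Y(\sigma)=Y^\circ(\sigma)\times S^1,\qquad \xi(y,z)=\xi(y)z.$$
Here $Y^\circ(\sigma)$ is identified with $Y^\circ(\sigma)\times\{1\}$. It is aspherical by Lemma \ref{l:thick} applied to $\partial\sigma$, so we do get a thickening. By induction, $\dim Y^\circ(\sigma)=\dim\sigma$ and $\dim Y(\sigma)=\dim\sigma+1$.

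Let $\widehat Y\to Y$ be the pull-back of $\R\to S^1$ under $\xi$. The preimage of $Y(\sigma)$ is
$$\widehat Y(\sigma)=\{(y,z,r)\in Y^\circ(\sigma)\times S^1\times\R:\ \xi(y)z=e^{2\pi ir}\}\cong Y^\circ(\sigma)\times\R.$$
It is therefore $(\dim\sigma)$-finite. It follows that the preimage $\widehat Y(M)$ is $(\dim M)$-finite for every subcomplex $M$ of $W$. Indeed, adding a top-dimensional simplex $\sigma$ attaches $\widehat Y(\sigma)$ along $\widehat Y(\partial\sigma)$, so induction and Lemma \ref{l:fin}(a) apply. Thus $\widehat Y$ is $k$-finite.

The inclusion $W\subset Y$ is fillable by Lemma \ref{l:thick}. So is $\widehat W\subset\widehat Y$, because a covering of $\widehat Y$ is a covering of $Y$. The map $\widehat W\to A$ is equivariant and is a homotopy equivalence. By Lemma \ref{l:fill}(b), we can take $V=\widehat Y\cup_{\widehat W}A\simeq\widehat Y$.
\end{proof}

\subsection{Acyclic complexes}

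Fix a finite aspherical acyclic 2-complex $\Lambda$ with a $\pi_1$-injective subcomplex $S^1\subset\Lambda$. The presentation complex of Higman's four-generator group, with the loop of one generator, is an example \cite{DV}. The treatment of doubles in the next proof goes back to Baumslag, Dyer and Heller \cite{BDH}, and the induction is a relative form of Maunder's proof \cite{Mau} of the Kan--Thurston theorem.

\begin{lemma}\label{l:acyc}
Every finite complex $X$ of dimension at most $k-1$ is a subcomplex of a finite acyclic complex $D$ of dimension at most $k$ such that the inclusion $X\subset D$ is fillable.
\end{lemma}

\begin{proof}
We may assume that $X$ is simplicial: otherwise treat a simplicial model and push out along its homotopy equivalence to $X$. Let $uX$ be the cone on $X$ with apex $u$. We construct a thickening $Y$ of $uX$ in which $Y(\emptyset)$ is a point and every $Y(\tau)$ is acyclic of dimension at most $\dim\tau+1$. By the Mayer--Vietoris sequence, each $Y(M)$ is then acyclic as soon as it is defined. By Lemma \ref{l:thick}, the complex $D=Y(X)$ will be as required.

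Let $Y(u)$ be an arc joining $u$ to $Y(\emptyset)$. Let $\sigma$ be a $j$-simplex of $X$, and suppose that the thickening has been constructed over $u\partial\sigma$ (which is $u$ if $j=0$). We define $Y(\sigma)$ and then $Y(u\sigma)$. Put
$$B=Y^\circ(\sigma),\qquad C=Y(u\partial\sigma)\cup_{u\partial\sigma}u\sigma.$$
Then $B\subset C$, $\dim B\le j$, $\dim C\le j+1$, and $C$ is acyclic. The complex $B$ is a deformation retract of $Y(\partial\sigma)\cup_{\partial\sigma}u\sigma$. So Lemma \ref{l:thick}, applied to $\partial\sigma\subset u\partial\sigma$ with $K=u\sigma$, shows that $B$ and $C$ are aspherical and that $B\subset C$ is $\pi_1$-injective. We let $Y(\sigma)$ be a second copy of $C$, attached along $B$.

Now $Y^\circ(u\sigma)$ is the double $C\cup_BC$. Consider the maps
$$C\cup_BC\ \simeq\ (C\times\{0,1\})\cup(B\times[0,1])\ \longrightarrow\ C\cup_B(B\times S^1)\ \longrightarrow\ C\cup_B(B\times\Lambda).$$
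The first arrow lifts to an inclusion into the cyclic cover $(C\times\Z)\cup(B\times\R)$, which is obtained, up to homotopy, by attaching further copies of $C$ along $B$. The second arrow attaches $B\times\Lambda$ along $B\times S^1$. By Lemma \ref{l:wh}, all these complexes are aspherical and both arrows are $\pi_1$-injective. The last complex is acyclic, because $C$ is acyclic and $B\to B\times\Lambda$ is a homology equivalence. Let $Y(u\sigma)$ be the mapping cylinder of the composition. Its dimension is at most $j+2=\dim(u\sigma)+1$.
\end{proof}

\section{The main construction}

In this section we introduce a class of complexes to which Lemma \ref{l:per} extends. To every recursive complex $X$ we then assign a complex $\XX$ from this class.

\subsection{Preliminaries on counter machines}

A \emph{machine with $d$ counters} has a finite set $Q$ of states, including a start state and a stop state. A \emph{configuration} is a pair $(q,w)\in Q\times\N^d$. Every state $q$ other than the stop state carries one instruction of the form
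$$\text{if } w_i=0,\text{ go to }(q',w+c');\qquad\text{if } w_i>0,\text{ go to }(q'',w+c'').$$
Here $c'\in\N^d$ and $c''\in -e_i+\N^d$, where $e_i$ is the $i$-th basis vector, and $i,q',q'',c',c''$ depend only on $q$. The \emph{graph} $\Gamma$ of the machine has the configurations as vertices, and one edge from each non-stop configuration to its successor. For $m\le d$ we identify $\N^m$ with $\N^m\times\{0\}\subset\N^d$. The \emph{input configuration} of $v\in\N^m$ is $(\mathrm{start},v)$.

\begin{lemma}\label{l:mach}
Let $S\subset\N^m$ be recursively enumerable. For all large $d$ there is a machine with $d$ counters such that
\begin{enumerate}
\item every component of $\Gamma$ is a tree containing at most one input configuration and at most one stop configuration;
\item the component of the input configuration of $v$ contains a stop configuration if and only if $v\in S$.
\end{enumerate}
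\end{lemma}

\begin{proof}
Counter machines compute all partial recursive functions \cite[Chapter 11]{Min}. So some machine, with counters $z_1,z_2,\dots$, stops exactly on the inputs from $S$. Add counters $x_1,\dots,x_m$, which now hold the input, counters $y_1,\dots,y_m$, a clock counter, and any number of idle counters. Precede the program by $m$ loops. The $i$-th loop subtracts 1 from $x_i$ and adds 1 to $y_i$ and $z_i$, as long as $x_i>0$. Let every instruction add 1 to the clock.

At most one edge leaves each vertex of $\Gamma$. Hence every cycle is directed, and the clock excludes directed cycles. For the same reason, the computations starting at two vertices of one component meet. So a component has at most one stop configuration, and all its computations reach that configuration if it exists. Finally, the numbers $x_i+y_i$ are constant on components, and they distinguish the input configurations.
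\end{proof}

\subsection{Arithmetic complexes}

\begin{df}
A $\Delta$-complex $X$ is \emph{arithmetic} if its set of simplices can be identified with $\Sigma\times\Z$, for a finite set $\Sigma$ of \emph{types}, so that the following holds. All simplices $(\alpha,m)$ of one type $\alpha$ have the same dimension $k$. For each non-empty face $\tau$ of $\Delta^k$ there are a type $\alpha|\tau$ and integers $a_\tau\ne0$ and $b_\tau$, depending on $\alpha$, such that the $\tau$-face of $(\alpha,m)$ is $(\alpha|\tau,\ a_\tau m+b_\tau)$ for all $m\in\Z$.
\end{df}

\begin{lemma}\label{l:arith}
An arithmetic complex $X$ of dimension at most $n$ has a fillable map to a finite complex of dimension at most $n$.
\end{lemma}

\begin{proof}
By induction on $k$ we construct, for each type $\alpha$ of dimension $k$, complexes
$$\partial V_\alpha\subset A_\alpha\subset V_\alpha$$
on which an infinite cyclic group $\langle t_\alpha\rangle$ acts freely. They will have these properties.
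\begin{enumerate}[(i)]
\item $\partial V_\alpha$ is a union of copies of the complexes $V_{\alpha|\tau}$, one for each proper face $\tau$ of $\Delta^k$. The copies intersect as the faces do, and those indexed by the proper faces of $\tau$ make up $\partial V_{\alpha|\tau}$. On the copy of $V_{\alpha|\tau}$, the element $t_\alpha$ acts as $t_{\alpha|\tau}^{a_\tau}$.
\item $A_\alpha$ is obtained by attaching $\Delta^k\times\Z$ to $\partial V_\alpha$, so that each proper face $\tau\times\{m\}$ is identified with the simplex $\tau\times\{a_\tau m+b_\tau\}$ in the copy of $V_{\alpha|\tau}$. Here $t_\alpha(x,m)=(x,m+1)$.
\item $\partial V_\alpha$ is $(k-1)$-finite, $V_\alpha$ is $k$-finite, and $A_\alpha\subset V_\alpha$ is fillable.
\end{enumerate}

To build $\partial V_\alpha$, go through the proper faces $\tau$ in order of increasing dimension and attach a new copy of $V_{\alpha|\tau}$ along $\partial V_{\alpha|\tau}$. Different faces get different copies even if their types coincide. The result is $(k-1)$-finite by Lemma \ref{l:fin}(a). The coefficients $a_\tau$ multiply when face maps are composed, so the maps $t_{\alpha|\tau}^{a_\tau}$ agree on overlaps and define $t_\alpha$. The action is free since all $a_\tau\ne0$.

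For each $m$, the simplices $\tau\times\{a_\tau m+b_\tau\}$ form a copy of $\partial\Delta^k$. These copies are disjoint, and $t_\alpha$ takes the $m$-th to the $(m+1)$-st. So (ii) defines $A_\alpha$ with its action. The quotient $A_\alpha/\langle t_\alpha\rangle$ is $\partial V_\alpha/\langle t_\alpha\rangle$ with one $k$-cell attached, so it is $k$-finite by Lemma \ref{l:fin}. Lemma \ref{l:per} now provides $V_\alpha$.

We assemble these complexes, this time using one copy of each. Let $U_{-1}=\emptyset$. Obtain $U_k$ from $U_{k-1}$ by attaching $V_\alpha$, for each type $\alpha$ of dimension $k$, along the map $\partial V_\alpha\to U_{k-1}$ that is the natural map on each copy of $V_{\alpha|\tau}$. Then $U_k$ is $k$-finite by Lemma \ref{l:fin}(a).

Suppose that the skeleton $X^{(k-1)}$ lies in $U_{k-1}$ and that this inclusion is fillable. By (ii), attaching only the subcomplexes $A_\alpha$ gives $U_{k-1}\cup_{X^{(k-1)}}X^{(k)}$. Both inclusions
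$$X^{(k)}\ \subset\ U_{k-1}\cup_{X^{(k-1)}}X^{(k)}\ \subset\ U_k$$
are pushouts of fillable maps. So by Lemma \ref{l:fill} and induction, $X\subset U_n$ is fillable. It remains to replace $U_n$ by a finite model.
\end{proof}

\subsection{Counter complexes}

For $I\subset\{1,\dots,d\}$, let $\N^I$ be the set of vectors in $\N^d$ supported on $I$. An \emph{orthant} is a set $b+\N^I$ with $b\in\Z^d$.

\begin{df}
Let $\Z^d$ act freely on a complex $P$ with finitely many orbits of cells. A subcomplex $X\subset P$ is a \emph{counter complex} if for each cell $e$ of $P$ the set $O_e=\{w\in\Z^d: w+e\subset X\}$ is a finite union of orthants.
\end{df}

For example, the graph $\Gamma$ of a machine is a counter complex. The ambient graph $\widetilde\Gamma$ has vertex set $Q\times\Z^d$, and has edges for both alternatives of the instruction at every non-stop vertex.

\begin{prop}\label{p:counter}
If $X$ is a counter complex of dimension at most $n$, then $\N\times X$ has a fillable map to a finite complex of dimension at most $n$.
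\end{prop}

\begin{proof}
We first triangulate, following the proof of \cite[Theorem 2C.5]{Hat} one orbit of cells at a time, in order of increasing dimension. Let $e$ represent an orbit, and let $P_e$ be the smallest subcomplex containing the image of its attaching map. It has already been replaced by a simplicial model $P_e^*$. Replace $e$ by the simplicial mapping cone of a simplicial map from a sphere to $P_e^*$ that represents the attaching map, and translate this choice by $\Z^d$. Each cell is thus replaced by finitely many open simplices of no larger dimension. The simplices that replace the cells of a subcomplex form a subcomplex homotopy equivalent to it. In particular, $X$ is replaced by a counter complex. After a barycentric subdivision, $P$ is a $\Delta$-complex and the action commutes with the face maps.

Choose representatives $\sigma$ of the orbits of simplices so that all $O_\sigma\subset\N^d$. Let $p_1,\dots,p_d$ be distinct odd primes, and write $p^w=\prod p_i^{w_i}$. Let $J$ be the set of odd integers, of either sign, prime to all $p_i$. It is countably infinite, so by Lemma \ref{l:arith} it suffices to show that $J\times X$ is arithmetic.

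The map $(j,w)\mapsto jp^w$ is a bijection from $J\times\N^d$ to the odd integers. Give the simplex $(j,w+\sigma)$ the name $(\sigma,jp^w)$. The image of $J\times(b+\N^I)$ consists of the odd $m$ such that $p_i^{b_i}$ divides $m$ for all $i$, and $p_i^{b_i+1}$ does not divide $m$ for $i\notin I$. Hence the set $R_\sigma$ of those $m$ for which $(\sigma,m)$ is a name is a finite union of residue classes. If a face of $\sigma$ equals $c+\tau$, where $c\in\Z^d$ and $\tau$ is a representative, then the same face of $(\sigma,m)$ is $(\tau,p^cm)$.

In order of increasing $\dim\sigma$, split $R_\sigma$ into residue classes modulo a positive integer $q_\sigma$. Choose $q_\sigma$ so divisible that $p^cq_\sigma/q_\tau$ is an integer for every face $c+\tau$ of $\sigma$. Take these classes as types, identifying $r+q_\sigma\Z$ with $\Z$ by $r+q_\sigma m\mapsto m$. Each face map then sends a type into a single type, by an affine map with non-zero integer slope $p^cq_\sigma/q_\tau$.
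\end{proof}

\subsection{The complex $L$}

Fix $n\ge2$. Let $s_0,\dots,s_n$ be the barycentric coordinates on $\Delta^n$, and put
$$L=\{(s,x)\in\Delta^n\times\R^{n+1}:\ x_j\in\Z\text{ whenever } s_j>0\}.$$
Let $L_+$ be the part of $L$ where all $x_j\ge0$. The space $L$ is a polyhedral complex. Its cells are the products $\Delta^I\times c$, where $\Delta^I$ is the face of $\Delta^n$ with vertex set $I$ and $c$ is a cube of the integer grid on which the coordinates $x_j$, $j\in I$, are constant. Such a cell has dimension at most $(|I|-1)+(n+1-|I|)=n$. We triangulate $L$ by barycentric subdivision, with the usual ordering of the vertices of each simplex. The group $\Z^{n+1}$ acts freely on $L$ by translations, with finitely many orbits of simplices.

\begin{notation}
Let $\mathcal S$ be a set of representatives of these orbits, chosen so that $v+\sigma\subset L_+$ if and only if $v\in\N^{n+1}$. For a subcomplex $M\subset L_+$ and $\sigma\in\mathcal S$ put $S_\sigma(M)=\{v\in\N^{n+1}: v+\sigma\subset M\}$.
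\end{notation}

\begin{lemma}\label{l:L}
Every countable simplicial complex $X$ of dimension at most $n$ is homotopy equivalent to a subcomplex $M\subset L_+$. If $X$ is recursive, $M$ can be chosen with all $S_\sigma(M)$ recursively enumerable.
\end{lemma}

\begin{proof}
Let $\Omega$ be the join of $n+1$ copies of $\N$, and let $[v]_j$ be the vertex $v$ in the $j$-th copy. Number the vertices of $X$, and code finite sets of numbers by numbers. Sending the barycenter of the $j$-simplex with code $v$ to $[v]_j$ identifies the barycentric subdivision $\sd X$ with a subcomplex of $\Omega$.

The map $\pi\colon L_+\to\Omega$, $\pi(s,x)=\sum_{s_j>0}s_j[x_j]_j$, takes each open cell onto an open simplex. So $M=\pi^{-1}(\sd X)$ is a subcomplex, and its simplices can be enumerated if those of $X$ can. The preimage of the closed simplex with vertices $[v_j]_j$, $j\in I$, is
$$\{(s,x):\ s\in\Delta^I,\ x\ge0,\ x_j=v_j\text{ whenever }s_j>0\}.$$
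Put $v_j=0$ for $j\notin I$. Moving $x$ linearly to $v$ retracts this set onto $\Delta^I\times\{v\}$, so it is contractible. By Lemma \ref{l:carrier}, $M\simeq X$.
\end{proof}

\subsection{Replacing simplices by acyclic blocks}

We define finite acyclic complexes $D_k$ of dimension at most $k$, and a complex $T(M)$ for every countable ordered simplicial complex $M$ of finite dimension. Let $D_0$ be a point, and let $T(M)=M$ if $\dim M\le0$. Suppose that $T$ is defined in dimensions less than $k$. Fix a complex $D_k\supset T(\partial\Delta^k)$ given by Lemma \ref{l:acyc}. If $\dim M=k$, obtain $T(M)$ from $T(M^{(k-1)})$ by attaching a copy $T(\sigma)$ of $D_k$ along $T(\partial\sigma)$ for each $k$-simplex $\sigma$.

The construction commutes with order-preserving embeddings, and $\dim T(M)\le\dim M$. By Lemma \ref{l:fill}, the inclusion $T(N)\subset T(M)$ is fillable for every subcomplex $N\subset M$. Taking $N=\emptyset$, we see that $T(M)$ is aspherical.

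\begin{notation}
For a simplex $\sigma$ of $L$, put $F_\sigma=T(\sigma)$ if $\dim\sigma<n$, and $F_\sigma=T(\partial\sigma)$ if $\dim\sigma=n$. This is a finite aspherical subcomplex of $T(L^{(n-1)})$, of dimension at most $n-1$. For a subcomplex $M\subset L_+$, let $T^+(M)$ be $T(M^{(n-1)})$ with a separate cone attached over $F_\sigma$ for each simplex $\sigma$ of $M$. Finally, put
$$T^*(M)=T(L_+^{(n-1)})\cup_{T(M^{(n-1)})}T^+(M).$$
\end{notation}

\begin{lemma}\label{l:switch}
There is a fillable map $M\to T^*(M)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a closed simplex of $M$. The complex $T^+(\sigma)$ is the cone on $F_\sigma$, with further cones attached over the acyclic subcomplexes $F_\tau$ for the proper faces $\tau$ of $\sigma$. Collapsing the first cone gives a wedge of suspensions of acyclic complexes, which is contractible. By Lemma \ref{l:carrier}, $T^+(M)\simeq M$. The inclusion $T^+(M)\subset T^*(M)$ is fillable by Lemma \ref{l:fill}(b).
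\end{proof}

\subsection{The complex $\XX$}\label{ss:X}

Let $X$ be a recursive complex of dimension at most $n$, and take $M\simeq X$ from Lemma \ref{l:L}. For each $\sigma\in\mathcal S$, let $\Gamma_\sigma$ be the graph of a machine given by Lemma \ref{l:mach} for the set $S_\sigma(M)$. We use the same number $d$ of counters for all $\sigma$.

\begin{df}
The complex $\XX$ consists of $T(L_+^{(n-1)})$ and, for each $\sigma\in\mathcal S$,
\begin{itemize}
\item the product $F_\sigma\times\Gamma_\sigma$;
\item for each $v\in\N^{n+1}$, a cylinder $F_\sigma\times[0,1]$ joining $F_{v+\sigma}$ to $F_\sigma\times\{(\mathrm{start},v)\}$;
\item for each $w\in\N^d$, a cone over $F_\sigma\times\{(\mathrm{stop},w)\}$.
\end{itemize}
\end{df}

\section{The main result}

\begin{theorem}\label{th:main}
Let $n\ge2$ and let $X$ be a recursive complex of dimension at most $n$.
\begin{enumerate}
\item There is a fillable map from $\N\times X$ to a finite complex of dimension at most $n$.
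\item If $X$ is connected and aspherical, there is a fillable map from $X$ to a finite connected aspherical complex of dimension at most $n$.
\end{enumerate}
\end{theorem}

Theorem \ref{A} follows from part (2) and Lemma \ref{l:mal}.

\subsection{The map from $X$ to $\XX$}

\begin{lemma}\label{l:X}
The complex $\XX$ of Section \ref{ss:X} is a counter complex of dimension at most $n$, and there is a fillable map $X\to\XX$.
\end{lemma}

\begin{proof}
The dimension bound holds because $\dim F_\sigma\le n-1$. Form $P$ in the same way as $\XX$, but from $T(L^{(n-1)})\times\Z^{d-n-1}$ and the products $F_\sigma\times\widetilde\Gamma_\sigma$, with a cylinder and a cone for every vector in $\Z^d$. Then $\Z^d$ acts freely on $P$ with finitely many orbits of cells, and $\XX\subset P$. For suitable representatives $e$, each set $O_e$ is one of the orthants
$$\N^{n+1},\qquad \N^d,\qquad \{w\in\N^d:w_i=0\},\qquad e_i+\N^d.$$
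So $\XX$ is a counter complex.

Let $\Theta$ be a component of some $\Gamma_\sigma$. It is a tree. Consider $F_\sigma\times\Theta$ together with the cylinder and the cone attached to it; by Lemma \ref{l:mach} there is at most one of each. There are three cases.

If $\Theta$ contains the input configuration of some $v\in S_\sigma(M)$, it also contains a stop configuration. Then this piece is contractible and meets the rest of $\XX$ in $F_{v+\sigma}$. So it can be replaced by a cone over $F_{v+\sigma}$.

If $\Theta$ contains the input configuration of some $v\notin S_\sigma(M)$, there is no cone, and the piece deformation retracts onto $F_{v+\sigma}$.

If $\Theta$ contains no input configuration, the piece is a component of $\XX$. It is contractible or homotopy equivalent to $F_\sigma$, hence aspherical.

Thus $\XX$ is homotopy equivalent to the disjoint union of $T^*(M)$ and an aspherical complex. Since $X\simeq M$, Lemmas \ref{l:switch} and \ref{l:fill} finish the proof.
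\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemmas \ref{l:X} and \ref{l:fill}(c), there is a fillable map $\N\times X\to\N\times\XX$. Composing it with the map from Proposition \ref{p:counter} gives (1). If $X$ is aspherical, the inclusion $\{0\}\times X\subset\N\times X$ is fillable by Lemma \ref{l:fill}(d). Compose it with the map from (1), and keep only the component of the target that contains the image of $X$. This component is aspherical by Lemma \ref{l:mal}.
\end{proof}

\subsection{Groups of finite homological dimension}

\begin{lemma}\label{l:compress}
Let $n\ge2$, let $\hd G\le n$, and let $B$ be a $K(G,1)$. Then the inclusion of any finite subcomplex $K\subset B$ is homotopic to a map into $B^{(n)}$.
\end{lemma}

\begin{proof}
The image of a finite complex lies in a finite subcomplex. So it is enough to deform $K$ into $B^{(m)}$ when $\dim K=m+1$ and $m\ge n$.

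Let $C_*$ be the cellular chain complex of the universal cover of $B$, and let $Z_m\subset C_m$ be the module of cycles. By the Hurewicz theorem, $\pi_m(B^{(m)})=Z_m$. The obstruction to extending $K^{(m)}\subset B^{(m)}$ over $K$ is the cocycle $e\mapsto\partial e\in Z_m$, where $e$ runs over the lifts of the $(m+1)$-cells of $K$.

Since $\hd G\le m$, the module $C_m/Z_m$ is flat. If the quotient of a free module by a submodule is flat, then for any finite subset of the submodule there is a homomorphism from the free module to the submodule that fixes this subset pointwise \cite[Theorem 4.23]{Lam}. So some homomorphism $\theta\colon C_m\to Z_m$ satisfies $\theta(\partial e)=\partial e$ for all these $e$. In other words, the obstruction is a coboundary. Hence there is a map $K\to B^{(m)}$ equal to the inclusion on $K^{(m-1)}\supset K^{(1)}$. As $B$ is aspherical, this map is homotopic in $B$ to the inclusion.
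\end{proof}

Part (1) of Theorem \ref{B} follows from Theorem \ref{A} and the next lemma.

\begin{lemma}\label{l:tel}
Let $n\ge2$. A recursively presented group $G$ with $\hd G\le n$ has a recursive $K(G,1)$ of dimension at most $n+1$.
\end{lemma}

\begin{proof}
Consider the $\Delta$-complex whose $k$-simplices are the arrays $(w_{ij})_{0\le i<j\le k}$ of words in the generators such that $w_{ij}w_{jl}=w_{il}$ in $G$. These arrays are recursively enumerable. The complex has a regular $G$-covering whose simplices are the tuples $(g_0,\dots,g_k)$ together with words $w_{ij}$ representing $g_i^{-1}g_j$. This covering is contractible: after choosing one word for each $g\in G$, one can cone all its simplices to the vertex $1$. So the second barycentric subdivision $B$ of our complex is a recursive $K(G,1)$, of infinite dimension.

We compute finite subcomplexes $K_0\subset K_1\subset\cdots$ of $B$, starting with a vertex. Given $K_i$, search for
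\begin{itemize}
\item a finite subcomplex $K_{i+1}$ containing $K_i$ and the first $i$ simplices of $B$;
\item a number $r$ and a simplicial map $g_i\colon\sd^rK_i\to K_{i+1}^{(n)}$;
\item a finite chain of contiguous simplicial maps $\sd^rK_i\to K_{i+1}$ joining $g_i$ to a simplicial approximation of the inclusion.
\end{itemize}
These data are finite and can be checked. They exist by Lemma \ref{l:compress}, because homotopic maps from a finite complex have simplicial approximations in the same contiguity class after enough barycentric subdivisions \cite[Section 3.5]{Spa}. So the search ends.

Consider the sequence
$$K_0^{(n)}\subset K_0\xrightarrow{g_0}K_1^{(n)}\subset K_1\xrightarrow{g_1}K_2^{(n)}\subset\cdots.$$
Its mapping telescope is homotopy equivalent to the telescope of any infinite subsequence. The maps $K_i\to K_{i+1}$ are homotopic to the inclusions, so their telescope is equivalent to $B$. The telescope of the maps $K_i^{(n)}\to K_{i+1}^{(n)}$ is therefore a $K(G,1)$ of dimension at most $n+1$. It has a computable triangulation: join $K_i^{(n)}$ to its $r$-th subdivision by triangulated prisms, and then use the simplicial mapping cylinder of the restriction of $g_i$.
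\end{proof}

\subsection{The extra dimension is needed}

Fix $n\ge2$ and an effective list of Turing machines. Let $F$ be the group with generators $x_i,y_i$, $i\in\N$, and with the relation $x_i=y_i^m$ whenever the $i$-th machine, started on the empty tape, halts after exactly $m\ge1$ steps. This group is free and recursively presented. Let $g_0=1,g_1,g_2,\dots$ be an effective list of generators of $G_0=F\times\Z^{n-1}$. As in \cite{HNN}, put
$$G=\langle G_0,a,b,t\mid t^{-1}a^{-i}ba^it=g_ib^{-i}ab^i,\ i\in\N\rangle.$$
This is an HNN extension of $G_0*\langle a,b\rangle$ with free associated subgroups. It contains $G_0$, is generated by $a,b,t$, and is recursively presented. By Lemma \ref{l:wh}, it has an $n$-dimensional $K(G,1)$.

\begin{lemma}[Part (2) of Theorem \ref{B}]
The group $G$ embeds into no group $H$ of type F with $\cd H\le n$. If $n\ge3$, then $G$ embeds into a finitely presented group with an $n$-dimensional classifying space.
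\end{lemma}

\begin{proof}
Suppose that $G\le H$. Fix a finite presentation of $H$ and a resolution $C_*$ of $\Z$ by finitely generated free $\Z H$-modules with chosen bases. Since $\cd H\le n$, there is a projection $\rho\colon C_n\to C_n$ whose kernel is $\ker\partial_n$, and
\begin{equation}\label{e:res}
0\to\rho C_n\to C_{n-1}\to\dots\to C_0\to\Z\to0
\end{equation}
is a projective resolution. The differentials and $\rho$ are given by fixed finite matrices.

As $G$ is finitely generated, we can compute from $i$ words in $H$ for the standard generators of $A_i=\langle x_i\rangle\times\Z^{n-1}\cong\Z^n$. There is an augmentation-preserving $A_i$-chain map from the Koszul resolution of $A_i$ to $C_*$. Such a map is given by finitely many elements of $\Z H$ subject to finitely many equations. Equality in $\Z H$ is recursively enumerable, so we can find one by search. Applying $\rho$ in degree $n$ gives a chain map to \eqref{e:res}. Let $c_i\in\rho C_n$ be the image of the top generator. We have computed it as a sum of some number $N_i$ of terms $\pm he$, where $h\in H$ and $e$ is a basis element of $C_n$.

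Suppose that the $i$-th machine halts after $m$ steps. Then $A_i$ has index $m$ in $B_i=\langle y_i\rangle\times\Z^{n-1}$. Computing homology from \eqref{e:res}, we get
$$\Z\cong H_n(B_i)\ \subset\ \Z\otimes_{\Z B_i}\rho C_n\ \subset\ \Z\otimes_{\Z B_i}C_n.$$
The last group is free abelian, with a basis formed by the images of the elements $he$. The image of $c_i$ in it is the image of the fundamental class of $A_i$, that is, $m$ times a generator of $H_n(B_i)$. So it is non-zero and divisible by $m$, whence $m\le N_i$. This computable bound solves the halting problem, a contradiction.

Now let $n\ge3$ and let $X$ be a recursive triangulation of a presentation complex of $G$. Theorem \ref{th:main}(1) gives a fillable map from $\N\times X$ to a finite complex $Y$ of dimension at most 2. Map $X$ to an $n$-dimensional $K(G,1)$, say $B$, inducing the identity of $G$. The filling $Y\cup_{\N\times X}(\N\times B)$ is aspherical and has dimension $n$. By van Kampen's theorem its components have the same fundamental groups as those of $Y$, and one of these groups contains $G$.
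\end{proof}

\subsection{Countable groups}

\begin{proof}[Proof of Theorem \ref{D}]
We first recall why $G$ acts freely on a countable acyclic $n$-complex. Take the $(n-1)$-skeleton of the universal cover of a countable $K(G,1)$, and attach countably many free orbits of $(n-1)$-spheres at vertices. The only reduced homology of the result is in degree $n-1$. Since $\cd G\le n$, it is the sum of a countably generated projective module and a free module of infinite rank, so it is free. By the Hurewicz theorem a basis is represented by maps of spheres, also when $n=2$. Attach free orbits of $n$-cells along these maps.

Apply Lemma \ref{l:L} to a simplicial model of the quotient by $G$. We obtain a subcomplex $M\subset L_+$ and a map from $M$ to $B=K(G,1)$ under which the universal cover $\widetilde B$ pulls back to an acyclic complex. By Lemma \ref{l:carrier}, the pull-back $\widetilde T$ of $\widetilde B$ to $T(M)$ is acyclic as well.

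The subcomplex $T(L_+)$ of $T(L)$ is an aspherical counter complex. So Lemma \ref{l:fill} and Proposition \ref{p:counter} give fillable maps
$$T(M)\to T(L_+)\to\N\times T(L_+)\to Y,$$
where $Y$ is finite of dimension at most $n$. Replace $Y$ by the component containing the image of $T(M)$. The filling $E=Y\cup_{T(M)}B$ is aspherical, and $H=\pi_1E$ contains $G$.

In the universal cover of $E$, the preimage of $B$ is a disjoint union of copies of $\widetilde B$. The preimage of $T(M)$ consists of one copy of $\widetilde T$ for each of them. By the Mayer--Vietoris sequence, the preimage of $Y$ has the same homology as the universal cover of $E$, so it is acyclic. The group $H$ acts freely on it, with quotient $Y$.
\end{proof}

\subsection{There is no universal group}

\begin{prop}\label{p:univ}
Let $U$ be a recursively presented group containing every group with a finite classifying space of dimension at most $3$. Then $U$ contains $\Z^d$ for all $d$. In particular, $\cd U=\infty$.
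\end{prop}

\begin{proof}
Suppose that $U$ does not contain $\Z^d$. Let $W$ be the 2-skeleton of a triangulated $d$-torus, and run the proof of Lemma \ref{l:per} with $\xi$ constant on $W$. This gives a fillable inclusion $W\times\Z\subset\widehat Y$, where $\widehat Y$ is a connected 2-finite cyclic cover of a finite complex $Y$ of dimension at most 3. The group $\Pi=\pi_1\widehat Y$ is finitely presented. The copy $W\times\{i\}$ defines a homomorphism $\iota_i\colon\Z^d\to\Pi$. We may take $\iota_i=\alpha^i\iota_0$, where the automorphism $\alpha$ is induced by the deck translation, so $\iota_i$ is computable from $i$.

Since $\Pi$ is finitely presented, all homomorphisms $\Pi\to U$ can be listed effectively as $f_i$, $i\in\Z$, with repetitions allowed. No $f_i\iota_i$ is injective, so we can find by search a non-zero vector $w_i\in\ker f_i\iota_i$. Choose a coordinate in which $w_i$ is non-zero, and attach to $W\times\{i\}$ the mapping cylinder of the corresponding projection $W\to S^1$.

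The result is a filling, so it is aspherical. Its fundamental group $G$ is a quotient of $\Pi$ in which every $\iota_i(w_i)$ is non-trivial. Up to homotopy it is a recursive complex of dimension at most 3, since it is a computably specified subcomplex of the cyclic cover of one finite complex, namely $Y$ with all $d$ mapping cylinders attached. By Theorem \ref{A} and our assumption, $G$ embeds into $U$. The composition $\Pi\to G\to U$ equals some $f_i$, and yet it does not kill $\iota_i(w_i)$. This is a contradiction.
\end{proof}

\begin{rk}
Theorem \ref{th:main}(1) also applies to groups of infinite dimension. Let $G$ be any recursively presented group, let $B$ be the recursive $K(G,1)$ from the first paragraph of the proof of Lemma \ref{l:tel}, and let $n\ge2$. Take a fillable map from $\N\times B^{(n)}$ to a finite complex $Y$. Filling it by $\N\times B$ adds to $Y$ only cells of dimension greater than $n$. By Lemmas \ref{l:fill} and \ref{l:mal}, $G$ is a malnormal subgroup with the congruence extension property in a group of type $\mathrm F_n$. This gives another proof of the $\mathrm F_n$ embedding theorem of \cite{BM}, with these two properties added.
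\end{rk}

\end{document}
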